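\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\IG}{\operatorname{IG}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf 1}

\title{\bf Transience of reinforced random walks on transitive graphs
and their percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
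We prove that the linearly edge-reinforced random walk and the
vertex-reinforced jump process on a transitive graph have a transient phase if
and only if simple random walk on the graph is transient. The transient phase
survives Bernoulli percolation with $p$ close to $1$, and with any $p>p_c$ when
the graph has polynomial growth. The main tool is a new \emph{polymer
comparison inequality}, valid on every finite network: the field of the
$\mathbb H^{2|2}$ sigma model is dominated in the convex order by the partition
function of every measure on paths in an independent inverse Gaussian
environment. On $\Z^3$ this gives a short proof of transience that avoids the
multiscale analysis of Disertori, Spencer, and Zirnbauer.

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be an infinite, connected, locally finite graph with a
distinguished vertex $o$. The \textbf{edge-reinforced random walk} (ERRW) of
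Coppersmith and Diaconis, with initial weight $a>0$, leaves its current position
along an edge $e$ with probability proportional to $a$ plus the number of earlier
crossings of $e$. The \textbf{vertex-reinforced jump process} (VRJP) \cite{DV},
with weights $(W_e)_{e\in E}$, runs in continuous time and jumps from $x$ to a
neighbour $y$ at rate $W_{xy}(1+L_y)$, where $L_y$ is the time already spent at
$y$. Large values of $a$ and $W$ correspond to weak reinforcement. We call either
process \textbf{transient} if it almost surely visits each vertex finitely
often. The graph $G$ is \textbf{transient} if its simple random walk is, and is
\textbf{transitive} if its automorphism group acts transitively on $V$. We write
$G_p$ for Bernoulli bond percolation on $G$ and $p_c$ for its critical
probability.

How robust is the transience of a transitive graph? For independent
perturbations this is now understood. Following Pemantle and Peres \cite{PP},
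Benjamini, Lyons, and Schramm \cite{BLS} conjectured that the infinite
percolation clusters of a transient Cayley graph are transient. Hutchcroft
\cite{Hut} proved this for all transient transitive graphs when $p$ is close to
$1$, using \cite{DGRSY}. Diskin, Easo, Radhakrishnan, Sudakov, and Tassion
\cite{DERST} have since proved it for all $p>p_c$; see also \cite{DLRSV}.

Reinforcement is a perturbation of a different kind. Both processes are mixtures
of random walks among random conductances, but these conductances have
long-range correlations and are governed by a spin system with a continuous
symmetry, the $\mathbb H^{2|2}$ model \cite{ST}. It is noted in \cite{Hut} that
the methods used there do not appear to bear on such systems. Strong
reinforcement makes both processes recurrent on every graph of bounded degree
\cite{ACK,ST}. Poudevigne \cite{Pou} proved that transience is monotone in the
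weights, and that both processes are recurrent for all constant weights when $G$
is recurrent. What remains is to decide which transient graphs have a transient
phase. This phase is known to exist on suitable trees \cite{Pem,BaSi}, on
nonamenable graphs \cite{ACK}, and on $\Z^d$ with $d\geq3$ \cite{ST,DST}, the last
case resting on the supersymmetric multiscale analysis of Disertori, Spencer, and
Zirnbauer \cite{DSZ}. As far as we know, these graphs and those that inherit the
property from them by monotonicity were the only known examples of bounded
degree. Our main theorem settles the problem for all transitive graphs.

\begin{theorem}[Characterisation of the transient phase]\label{thm:main}
Let $G$ be an infinite, connected, locally finite, transitive graph. The
following are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $G$ is transient.
\item The ERRW on $G$ is transient for all sufficiently large $a$.
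\item The VRJP on $G$ is transient for all sufficiently large constant weights $W$.
\end{enumerate}
\end{theorem}

Each process therefore has a non-trivial phase transition on a transitive graph
exactly when the graph is transient. Reinforcement can also be combined with
percolation. The second assertion of the next theorem applies in particular to
every supercritical cluster in $\Z^d$ with $d\ge3$.

\begin{theorem}\label{thm:perc}
Let $G$ be a connected, locally finite, transient, transitive graph. There exists
$p_0<1$ with the following property. For each $p>p_0$ there exists $w<\infty$
such that $G_p$ almost surely has an infinite cluster on which the VRJP with
$W\geq w$ and the ERRW with $a\geq 2w$ are transient from every starting point.
If $G$ has polynomial growth then we may take $p_0=p_c$.
\end{theorem}

Both theorems come from a criterion that needs no symmetry. Following Benjamini,
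Pemantle, and Peres \cite{BPP}, we say that a measure on paths from $o$ to
infinity has \textbf{exponential intersection tails} with parameter $\theta<1$,
or EIT($\theta$), if two independent samples share at least $n$ edges with
probability $O(\theta^n)$.

\begin{theorem}\label{thm:criterion}
If a connected, locally finite graph admits an \emph{EIT($\theta$)} measure, then
its VRJP is transient for $W>\theta/(1-\theta)$ and its ERRW is transient for
$a>2\theta/(1-\theta)$.
\end{theorem}

An EIT measure on $\Z^3$ was constructed in \cite{BPP}, so this already recovers
the transience theorems of \cite{ST,DST}. For the Heisenberg group see
\cite{BeSc}. Whether every transient transitive graph carries such a measure was
left open in \cite{Hut}. We need this, and prove it in Section~\ref{sec:paths}.

The method also gives estimates on the $\mathbb H^{2|2}$ model itself. For a
finite set $\Lambda\ni o$, let $\psi_\Lambda$ be the exponential of the
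horospherical field of this model on $\Lambda$ with wired boundary conditions, as
defined in Section~\ref{sec:polymer}.

\begin{theorem}\label{thm:moments}
Let $G$ be a connected, locally finite, transient, transitive graph with constant
weights $W$. There exist positive constants $c$ and $C$, depending only on $G$,
such that
\[
\E\,\psi_\Lambda(o)^{q}=\E\,\psi_\Lambda(o)^{1-q}\leq \exp\left[Cq^2/W\right]
\]
for every finite $\Lambda\ni o$ and every integer $1\leq q\leq cW$.
\end{theorem}

\begin{remark}
The estimates of \cite{DSZ}, which concern $\Z^3$ with different boundary
conditions, control moments up to order $W^{1/8}$.
\end{remark}

\noindent\textbf{About the proof.}
Sabot and Zeng \cite{SZ} showed that the VRJP is transient when the martingale
$\psi_\Lambda(o)$ has a positive limit. On a tree this martingale is the
partition function of a polymer with independent weights. The analogy with
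polymers on other graphs has been pursued by Berger, Legrand, Poudevigne, and
Sabot \cite{BLPS}. In Section~\ref{sec:polymer} we show that on any graph
$\psi_\Lambda(o)$ fluctuates less than \emph{every} such polymer. Poudevigne's
monotonicity theorem lets us detach one edge at a time, provided that the paths
use that edge only as their first step. A general measure on paths need not have
such an edge. The key observation is that an \emph{optimal} measure always does,
by a maximum principle, and that we may optimise afresh after each edge is
removed. The resulting inequality plays the role that gauge symmetry and the
synchronisation argument of \cite{AMMSS} play in the work of Garban and Spencer
\cite{GS} on the XY model. We construct the paths in Section~\ref{sec:paths} and
assemble the proofs in Section~\ref{sec:proofs}.

\section{The polymer comparison inequality}\label{sec:polymer}

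For $w>0$, let $\IG(w)$ be the inverse Gaussian law on $(0,\infty)$, with density
$(w/2\pi a^3)^{1/2}e^{-w(a-1)^2/2a}$. If $A\sim\IG(w)$ then $\E A=1$ and
$\E A^2=1+1/w$. For $q\in\R$ and integers $n\geq1$ we also have
\begin{equation}\label{eq:IG}
\E A^q=\E A^{1-q},\qquad
\E A^n=\sum_{k=0}^{n-1}\frac{(n-1+k)!}{k!\,(n-1-k)!}\,(2w)^{-k}
\leq \exp\left[\frac1w\binom n2\right].
\end{equation}

A \textbf{network} is a finite, connected, loopless multigraph with vertex set
$\Lambda\cup\{\partial\}$ and positive edge weights $W_e$. Let $W_{xy}$ be the
total weight of the edges between $x$ and $y$, and let $\eta_x=W_{x\partial}$. For
$b\in\R^\Lambda$, let $H_b$ be the symmetric $\Lambda\times\Lambda$ matrix with
diagonal $b$ and off-diagonal entries $-W_{xy}$. By \cite{STZ,SZ,LW}, the function
\begin{equation}\label{eq:density}
\frac{\one(H_b\text{ is positive definite})}{(2\pi)^{|\Lambda|/2}\sqrt{\det H_b}}
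\exp\left[-\tfrac12\langle \one,H_b\one\rangle
-\tfrac12\langle\eta,H_b^{-1}\eta\rangle+\langle\eta,\one\rangle\right]
\end{equation}
is a probability density on $\R^\Lambda$. The \textbf{field} of the network is
$\psi=H_b^{-1}\eta$, where $b$ has this density, extended by $\psi(\partial)=1$.
It is positive almost surely. Given an infinite weighted graph and a finite set
of vertices $\Lambda$, we write $\psi_\Lambda$ for the field of the network
obtained by contracting the complement of $\Lambda$ to $\partial$. We also write
$\langle m,\psi\rangle=\sum_{x\in\Lambda\cup\{\partial\}} m_x\psi(x)$. We use the
following four facts.

\begin{enumerate}[label=(\Alph*)]
\item \emph{Elimination} \cite{SZ,LW}. Let $v\in\Lambda$ and $W_v=\sum_yW_{vy}$,
where the sum includes $y=\partial$. Then $A=W_v/b_v$ has law $\IG(W_v)$ and
$\psi(v)=A\sum_y W_{vy}\psi(y)/W_v$. Conditional on $A$, the restriction of
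$\psi$ to the other vertices is the field of the network with weights
$W_{xy}+AW_{xv}W_{vy}/W_v$. (To check this, take the Schur complement at $v$ in
\eqref{eq:density}.)

\item \emph{Monotonicity} \cite[Theorem 6]{Pou}. Let $\psi^-$ and $\psi^+$ be the
fields of two networks on the same vertices, with $W^-_{xy}\leq W^+_{xy}$ for all
$x,y$. Then $\E f(\langle m,\psi^+\rangle)\leq\E f(\langle m,\psi^-\rangle)$ for
every convex $f$ and every non-negative vector $m$.

\item \emph{Continuity.} The law of $\psi$ is weakly continuous in $(W_{xy})$.
This follows from \eqref{eq:density} and Scheff\'e's lemma.

\item \emph{Transience} \cite[Theorem 1]{SZ}. Let $(\Lambda_n)$ exhaust an
infinite, connected, locally finite weighted graph by finite connected sets
containing $o$. The variables $\psi_{\Lambda_n}(o)$ can be coupled to form a
martingale. If its limit is almost surely positive then the VRJP started at $o$
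is transient.
\end{enumerate}

Eliminating every vertex of $\Lambda$ other than $o$ shows that $\psi(o)$ is a
mixture of inverse Gaussian laws. In particular,
\begin{equation}\label{eq:symmetry}
\E\,\psi(o)^q=\E\,\psi(o)^{1-q}\qquad\text{for every }q\in\R.
\end{equation}

In this section a \emph{path} in a network is a simple path ending at $\partial$,
and we allow the trivial path at $\partial$. Let $A_e\sim\IG(W_e)$ be independent.
For a path $\gamma$ and a finite measure $\mu$ on paths, set
\[
Z_\gamma=\prod_{e\in\gamma}A_e\qquad\text{and}\qquad
Z_\mu=\sum_\gamma\mu(\gamma)Z_\gamma .
\]
The \textbf{source} of $\mu$ is the vector $m$ defined by
$m_x=\mu(\gamma\text{ starts at }x)$.

\begin{theorem}[Polymer comparison]\label{thm:polymer}
Let $\psi$ be the field of a network and let $\mu$ be a non-zero finite measure
on paths, with source $m$. The inequality
\begin{equation}\label{eq:polymer}
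\E f(\langle m,\psi\rangle)\leq \E f(Z_\mu)
\end{equation}
holds for every convex function $f:(0,\infty)\to[0,\infty)$.
\end{theorem}

No orientation is assumed: different paths may cross an edge in opposite
directions. Before proving the theorem we explain how it yields transience. Let
$G$ be an infinite graph with weights $W_e\geq0$, and let $\Lambda\ni o$ be
finite. An \textbf{exit path} is a simple path from $o$ that uses only edges of
positive weight and is stopped at its first vertex outside $\Lambda$. Define
\[
\cE_W(o,\Lambda)=\min_\mu\sum_{\gamma,\gamma'}\mu(\gamma)\mu(\gamma')
\prod_{e\in\gamma\cap\gamma'}\left(1+\frac1{W_e}\right),
\qquad \cE_W(o)=\sup_\Lambda\cE_W(o,\Lambda),
\]
where the minimum is over probability measures on exit paths and is infinite if
there are none. Truncating paths shows that $\cE_W(o,\Lambda)$ is increasing in
$\Lambda$. If $\cE_W(o)<\infty$ and $x$ is joined to $o$ by a path of positive
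weights, then $\cE_W(x)<\infty$, as we see by prepending that path and erasing
loops.

\begin{corollary}\label{cor:transient}
If all the weights are positive and $\cE_W(o)<\infty$, then the VRJP is transient
from every starting point.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:transient} given Theorem~\ref{thm:polymer}]
We have $\E Z_\gamma Z_{\gamma'}=\prod_{e\in\gamma\cap\gamma'}(1+1/W_e)$. Taking
$f(x)=x^2$ in \eqref{eq:polymer} and using \eqref{eq:symmetry} gives
\[
\E\,\psi_\Lambda(o)^{-1}=\E\,\psi_\Lambda(o)^2\leq\cE_W(o)
\]
for every finite $\Lambda\ni o$. By Fatou's lemma, the limit in (D) is almost
surely positive. The same argument applies at every other vertex.
\end{proof}

The proof of Theorem~\ref{thm:polymer} uses two lemmas. The first says that mass
may be moved across an edge if we then delete the edge and multiply the mass by
an inverse Gaussian variable.

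\begin{lemma}\label{lem:edge}
Let $e$ be an edge from $v\in\Lambda$ to $y\in\Lambda\cup\{\partial\}$ whose
deletion leaves the network connected. Let $\psi'$ be the field of the network
without $e$, and let $A\sim\IG(W_e)$ be independent of $\psi'$. If $m$ is a
non-negative vector, $0\leq t\leq m_v$, and $f:\R\to[0,\infty)$ is convex, then
\[
\E f(\langle m,\psi\rangle)\leq
\E f\bigl(\langle m-t\delta_v+tA\delta_y,\psi'\rangle\bigr).
\]
\end{lemma}

\begin{proof}
Write $w=W_e$. For $M\geq0$, form a new network by deleting $e$ and adding a
vertex $z$, joined to $y$ with weight $w$ and to $v$ with weight $M$. (When $M=0$
the second edge is absent.) Let $\psi_M$ be its field, and let
$Y_M=\langle m-t\delta_v+t\delta_z,\psi_M\rangle$. By (B), we have
$\E f(Y_M)\leq\E f(Y_0)$.

Now apply (A) at $z$. There is a variable $A_M\sim\IG(M+w)$ such that
\[
\psi_M(z)=A_M\,\frac{M\psi_M(v)+w\psi_M(y)}{M+w},
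\]
and conditional on $A_M$ the rest of $\psi_M$ is the field of the original
network with the weight of $e$ changed to $A_MMw/(M+w)$. Taking $M=0$ shows that
$\E f(Y_0)$ is the right-hand side of the claimed inequality. As $M\to\infty$ we
have $A_M\to1$ in probability, so (C) implies that $Y_M$ converges in law to
$\langle m,\psi\rangle$. The claim follows from Fatou's lemma.
\end{proof}

The second lemma is the maximum principle. Let $\mathcal F$ be the set of $C^2$
functions $f:\R\to[0,\infty)$ whose second derivative is bounded above and below
by positive constants.

\begin{lemma}\label{lem:max}
Let $f\in\mathcal F$ and let $F$ be a set of edges. Suppose that $\mu$ minimises
$\E f(Z_\mu)$ among the measures on paths in $F$ with a given source $m$, and that
$m$ does not vanish on $\Lambda$. Then there is a vertex $v\in\Lambda$ with
$m_v>0$ such that every path in the support of $\mu$ that visits $v$ starts at
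$v$.
\end{lemma}

\begin{proof}
For each path $\gamma$ in $F$, let $U(\gamma)=\E[f'(Z_\mu)Z_\gamma]$. Let $u(x)$
be the minimum of $U$ over the paths in $F$ that start at $x$, when there are
any. Moving mass from $\gamma$ to a path $\tilde\gamma$ with the same starting
point preserves the source, and changes $\E f(Z_\mu)$ at the initial rate
$U(\tilde\gamma)-U(\gamma)$. Hence $U(\gamma)=u(x)$ whenever $\gamma$ starts at
$x$ and $\mu(\gamma)>0$.

Fix such a path $\gamma$. Let $\alpha$ be a non-trivial terminal segment of
$\gamma$, let $e$ be its first edge, and let $\alpha^+$ be the rest of $\alpha$.
Then
\[
U(\alpha)-U(\alpha^+)=\E\bigl[f'(Z_\mu)(A_e-1)Z_{\alpha^+}\bigr].
\]
Condition on all the variables other than $A_e$. This determines
$Z_{\alpha^+}>0$, and makes $Z_\mu$ an affine function of $A_e$ whose slope is
positive because $\mu(\gamma)>0$. Thus $f'(Z_\mu)$ is strictly increasing in
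$A_e$, and since $\E A_e=1$ we obtain $U(\alpha)>U(\alpha^+)$. Removing the edges
of $\gamma$ one at a time, we deduce that $u(x)=U(\gamma)>u(y)$ for every vertex
$y\neq x$ of $\gamma$. Any $v$ that maximises $u$ on $\{x\in\Lambda:m_x>0\}$
therefore has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polymer}]
It suffices to consider $f\in\mathcal F$. Indeed, a non-negative convex function
on $(0,\infty)$ is an increasing limit of non-negative convex Lipschitz functions
on $\R$. Each of these is a uniform limit of smooth non-negative convex functions
with bounded second derivative. To such a function we may add $\delta x^2$ and
then let $\delta\downarrow0$, since $\E Z_\mu^2<\infty$.

Fix $f\in\mathcal F$ and $\varepsilon>0$. For a set of edges $F$, let $\psi^F$ be
the field of the network consisting of $F$ and an extra edge of weight
$\varepsilon$ from each $x\in\Lambda$ to $\partial$. The extra edges serve only to
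keep the network connected. We claim that
\begin{equation}\label{eq:induction}
\E f(\langle m,\psi^F\rangle)\leq\E f(Z_\mu)
\end{equation}
for every measure $\mu$ on paths in $F$, where $m$ is the source of $\mu$. Taking
$F$ to be the whole edge set and letting $\varepsilon\downarrow0$ then proves the
theorem, by (C) and Fatou's lemma.

We induct on $|F|$. If $m$ vanishes on $\Lambda$, as it must when $F$ is empty,
then both sides of \eqref{eq:induction} equal $f(m_\partial)$. Suppose not. The
left-hand side depends on $\mu$ only through $m$, and the measures on paths in
$F$ with source $m$ form a compact set. We may therefore assume that $\mu$
minimises the right-hand side. Let $v$ be given by Lemma~\ref{lem:max}, and let
$e=\{v,y\}$ be the first edge of some path from $v$ in the support of $\mu$. Every
path in the support that uses $e$ starts at $v$ and has $e$ as its first edge.
Let $t$ be the total mass of these paths.

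For $a>0$, define $\mu_a$ by removing the edge $e$ from each of these paths and
multiplying its mass by $a$, leaving all other paths unchanged. Then $\mu_a$ is a
measure on paths in $F\setminus\{e\}$ with source $m-t\delta_v+ta\delta_y$, and
$Z_{\mu_{A_e}}=Z_\mu$. We apply Lemma~\ref{lem:edge}, and then apply the induction
hypothesis conditionally on $A_e$, to obtain
\[
\E f(\langle m,\psi^F\rangle)
\leq\E f\bigl(\langle m-t\delta_v+tA_e\delta_y,\psi^{F\setminus\{e\}}\rangle\bigr)
\leq\E f(Z_{\mu_{A_e}})=\E f(Z_\mu).\qedhere
\]
\end{proof}

\section{Paths with few intersections}\label{sec:paths}

Throughout this section $G$ is transitive, $B(x,r)$ is the closed ball for the
graph distance $d(\cdot,\cdot)$, and $\vol(r)=|B(o,r)|$. The letters $c$ and $C$
denote positive constants that depend only on $G$ and may change from line to
line. Our goal is the following.

\begin{prop}\label{prop:paths}
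Let $G$ be a connected, locally finite, transient, transitive graph. There exist
$s_0>0$ and $C<\infty$ such that for every finite $\Lambda\ni o$ there is a random
simple path $\gamma$ from $o$, stopped on leaving $\Lambda$, with
\[
\E\,e^{sN}\leq e^{Cs}\qquad\text{for every }0\leq s\leq s_0.
\]
Here $N$ is the number of vertices shared by $\gamma$ and an independent copy
$\gamma'$.
\end{prop}

Two simple paths share at most as many edges as vertices. A weak limit as
$\Lambda\uparrow V$ is therefore an EIT measure, although we only use the finite
statement. We treat superpolynomial and polynomial growth separately.

\subsection{}\vspace{0pt}
\end{document}
```

The block above was cut off by a formatting error just before Section 3.1. Replace its last two lines (from `\subsection` through `\end{document}`) with the following, which completes the paper.

```latex
\subsection{Superpolynomial growth}

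Here we take the trace of a random walk and bypass the places where it is too
dense. Let $(X_t)_{t\geq0}$ be the lazy simple random walk, with transition
matrix $P$.

\begin{lemma}\label{lem:ball}
If $G$ does not have polynomial growth, then
$\P_x(X_t\in B(z,r))\leq C(r^3/t)^{32}$ for all $x,z\in V$ and all integers
$r,t\geq1$.
\end{lemma}

\begin{proof}
We first recall a standard heat kernel bound. Every finite $S\subseteq V$ with
$|S|\leq\vol(\rho)/2$ has at least $c|S|/\rho$ boundary edges. For unimodular
graphs this is the Coulhon--Saloff-Coste inequality \cite{CSC},
\cite[Lemma 7.2]{LMS}, and nonunimodular transitive graphs are nonamenable
\cite{SW}. Given a probability vector $g$, Cheeger's inequality applied to
$(g-2/\vol(\rho))_+$ yields
\[
\|g\|_2^2\leq C\rho^2\langle g,(I-P)g\rangle+4/\vol(\rho).
\]
Laziness gives $\|g\|_2^2-\|Pg\|_2^2\geq\langle g,(I-P)g\rangle$, so that
$\|P^t\delta_x\|_2^2\leq4/\vol(\rho)+e^{-ct/\rho^2}$. Since
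$\vol(\rho)\leq e^{C\rho}$, we conclude that $P^t(x,y)\leq5/\vol(\rho)$ whenever
$t\geq C\rho^3$.

The structure theorem of Tessera and Tointon \cite{TT}, which builds on
\cite{BGT}, implies that for each $K$ there exists $n_0$ such that a transitive
graph with $\vol(3n)\leq K\vol(n)$ for some $n\geq n_0$ has polynomial growth. In
our setting we therefore have $\vol(3n)/\vol(n)\to\infty$, and hence
$\vol(r)/\vol(\rho)\leq C(r/\rho)^{96}$ for all $\rho\geq r\geq1$. Take
$\rho=\lfloor(t/C)^{1/3}\rfloor$ and sum the heat kernel bound over $B(z,r)$. When
this $\rho$ is smaller than $r$, the lemma is trivial.
\end{proof}

Call a non-empty set $T\subseteq V$ \textbf{thin} if $|T\cap B(z,r)|\leq(2r)^6$
for every $z\in V$ and every integer $r\geq1$. Write
$\phi_T(y)=(1+d(y,T))^{-5}$.

\begin{lemma}\label{lem:khas}
If $G$ does not have polynomial growth, then
$\E_x\exp[s\sum_{t\geq0}\phi_T(X_t)]\leq e^{Cs}$ for every thin set $T$, every
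$x\in V$, and every $0\leq s\leq c$.
\end{lemma}

\begin{proof}
A point of $T$ within distance $r$ of $X_t$ must lie in $B(x,t+r)$. By
Lemma~\ref{lem:ball},
\[
\sum_{t\geq0}\P_x(d(X_t,T)\leq r)
\leq r^4+C\sum_{t\geq r^4}(t+r)^6\left(\frac{r^3}{t}\right)^{32}
\leq r^4+C\sum_{t\geq1}t^{-2}\leq Cr^4.
\]
Summing over dyadic values of $r$ gives
$\sum_t\E_x\phi_T(X_t)\leq M$ for a constant $M$ independent of $x$ and $T$. We
finish with Khas'minskii's argument. For $s\leq1$ we have
$e^{s\phi_T}\leq1+2s\phi_T$. Expanding the product over $t$ and using the Markov
property bounds the exponential moment by $\sum_{n\geq0}(2sM)^n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths} for superpolynomial growth]
Run $X$ from $o$ until the first time $\tau$ that it leaves $\Lambda$, and let
$\cR=\{X_0,\ldots,X_\tau\}$. For $z\in\cR$, let $r(z)\geq1$ be the largest integer
$r$ such that $|\cR\cap B(z,r)|\geq r^6$. Examine the points of $\cR$ in
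non-increasing order of $r(z)$, and select $z$ unless it lies in $B(z',3r(z'))$
for some previously selected $z'$. Let $T$ be the set of selected points. The
balls $B(z,r(z))$ with $z\in T$ are disjoint, and the balls $B(z,3r(z))$ cover
$\cR$.

The set $T$ is thin. Indeed, if $T\cap B(w,r)$ had more than $(2r)^6$ points,
each of them would satisfy $r(z)\geq2r$. Any two of them are within distance
$2r$, so they could not both have been selected.

We now define $\gamma$, beginning at time $t=0$. Choose $z\in T$ with
$X_t\in B(z,3r(z))$, and let $t'\leq\tau$ be the last time the walk is in this
ball. Follow geodesics from $X_t$ to $z$ and from $z$ to $X_{t'}$. If $t'<\tau$,
step to $X_{t'+1}$ and repeat with $t=t'+1$. Each $z$ is used at most once, and
contributes a set $Q_z\subseteq B(z,3r(z))$ of at most $7r(z)$ vertices. Erase
loops and stop on leaving $\Lambda$ to obtain $\gamma$.

Use primes for the objects belonging to the independent copy. If $Q_z$ meets
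$Q'_{z'}$ and $r(z)\geq r'(z')$, then $d(z,T')\leq6r(z)$. It follows that
$N\leq Y+Y'$, where
\[
Y=\sum_{z\in T}7r(z)\one\bigl(d(z,T')\leq6r(z)\bigr)
\]
and $Y'$ is defined symmetrically. If $z$ contributes to $Y$, then $B(z,r(z))$
contains at least $r(z)^6$ points of $\cR$, and $\phi_{T'}\geq(8r(z))^{-5}$ at
each of them. These balls are disjoint, so
\[
Y\leq7\cdot8^5\sum_{t\geq0}\phi_{T'}(X_t).
\]
The set $T'$ is thin and independent of $X$. Thus Lemma~\ref{lem:khas} gives
$\E e^{2sY}\leq e^{Cs}$ for small $s$. The same holds for $Y'$, and we conclude by
Cauchy--Schwarz.
\end{proof}

\subsection{Polynomial growth}

Suppose now that $G$ is transient and has polynomial growth. By the theorems of
Gromov and Trofimov \cite{Gro,Tro}, there is an integer $D$ such that
$cr^D\leq\vol(r)\leq Cr^D$ for all $r\geq1$, and transience forces $D\geq3$. The
graph is amenable, and hence unimodular \cite{SW}.

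We build the path from large scales to small scales by randomly displacing its
vertices. For the application to percolation, we allow the construction to stop
at an arbitrary integer scale $R\geq1$. Let $\ell\geq2$ be an integer to be chosen
and let $r_j=R\ell^j$. Let $\cN_j\ni o$ be a maximal set of vertices at mutual
distances at least $r_j$, and let $[y]_j$ be a closest point of $\cN_j$ to $y$, so
that $d(y,[y]_j)<r_j$. Two distinct points of $\cN_j$ are \textbf{adjacent} if
their distance is at most $3r_j$. Any two points of $\cN_j$, distinct or not, are
\textbf{close} if their distance is at most $100r_j$. By the volume bounds, a ball
of radius $1000r_j$ contains at most $C$ points of $\cN_j$.

\begin{lemma}\label{lem:net}
There exist $\ell$, $s_1>0$, and $C_1<\infty$, depending only on $G$, such that
the following holds for all $R,k\geq1$. There is a random finite connected subset
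$S_0$ of $\cN_0$ that contains $o$ and a point at distance at least $5r_k$ from
$o$, and that satisfies
\[
\E\,e^{sn_0}\leq e^{C_1s}\qquad\text{for every }0\leq s\leq s_1.
\]
Here $n_0$ is the number of close pairs in $S_0\times S_0'$, where $S_0'$ is an
independent copy of $S_0$. When $R=1$, the set $S_0$ is connected in $G$.
\end{lemma}

\begin{proof}
In this proof the constants $C$ do not depend on $\ell$, $R$, or $k$. Let $S_k$ be
the image under $[\,\cdot\,]_k$ of a fixed geodesic of length $10r_k$ starting at
$o$. Given a finite connected set $S_j\ni o$ in $\cN_j$ with $j\geq1$, make the
following choices.
\begin{itemize}
\item For each $u\in S_j$, choose $h_u\in B(u,r_j)$ uniformly and independently.
\item For each adjacent pair $u,v\in S_j$, choose a uniformly random geodesic
between $h_u$ and $h_v$, independently given these points.
\item Choose a geodesic from $o$ to $h_o$ by a deterministic rule.
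\end{itemize}
Let $S_{j-1}$ be the image under $[\,\cdot\,]_{j-1}$ of the union of these
geodesics. It is connected, contains $o$, and has a point within distance $2r_j$
of each point of $S_j$. Hence $S_0$ reaches distance at least
$9r_k-2\sum_{j=1}^kr_j\geq5r_k$ from $o$. If $R=1$ then $\cN_0=V$, and $S_0$ is a
connected union of geodesics.

For $u\in S_j$, let $T_u\subseteq S_{j-1}$ be the image of the geodesics chosen
at $u$, including the additional one if $u=o$. These geodesics have length at most
$5r_j$, so $T_u\subseteq B(u,7r_j)$ and $|T_u|\leq C\ell$. We claim that if
$u\neq o$ and $w\in\cN_{j-1}$ then
\begin{equation}\label{eq:pencil}
\P(T_u\text{ contains a point close to }w\mid S_j)\leq C\ell^{1-D}.
\end{equation}
This is the usual estimate for a pencil of curves, in the spirit of \cite{Sem}.
Let $\Gamma$ be one of the geodesics chosen at $u$, and let $\Gamma_{ab}$ denote a
uniformly random geodesic from $a$ to $b$. The mass-transport principle
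\cite[Chapter 8]{LP} gives, for every vertex $y$,
\[
\P(y\in\Gamma\mid S_j)
\leq\frac1{\vol(r_j)^2}\sum_{a,b\,:\,d(a,b)\leq5r_j}\P(y\in\Gamma_{ab})
=\frac1{\vol(r_j)^2}\sum_{b\in B(o,5r_j)}\bigl(d(o,b)+1\bigr)\leq Cr_j^{1-D}.
\]
If $\Gamma$ meets $B(w,101r_{j-1})$, then $B(w,102r_{j-1})$ contains either $h_u$
or at least $r_{j-1}$ vertices of $\Gamma$. These events have probability at most
$C\ell^{-D}$ and $C\ell^{1-D}$ respectively, which proves \eqref{eq:pencil}.

Run an independent copy of the whole construction, and let $n_j$ count the close
pairs in $S_j\times S'_j$. Condition on $S_j$ and $S'_j$. A close pair in
$T_u\times T'_{u'}$ can exist only if $u$ and $u'$ are close. Thus
$n_{j-1}\leq\sum Y_{u,u'}$, where the sum is over the close pairs in
$S_j\times S_j'$ and $Y_{u,u'}$ counts the close pairs in $T_u\times T'_{u'}$. We
always have $Y_{u,u'}\leq C\ell$. Unless $u=u'=o$, applying \eqref{eq:pencil} to
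one of the two copies shows that $Y_{u,u'}$ has conditional mean at most
$C\ell^{2-D}$.

Colour the close pairs $(u,u')$ with $\chi\leq C$ colours, so that distinct pairs
of the same colour have first coordinates more than $206r_j$ apart. Their second
coordinates are then more than $6r_j$ apart. The variables $Y_{u,u'}$ of a single
colour depend on disjoint sets of random choices, and so are conditionally
independent. Bound $Y_{o,o}$ deterministically, apply H\"older's inequality to the
colour classes, and use $e^x\leq1+2x$ on $[0,1]$. For $0\leq s\leq c/\ell$ this
yields
\[
\E\left[e^{sn_{j-1}}\mid S_j,S'_j\right]
\leq\exp\left[C\ell s+C\ell^{2-D}sn_j\right].
\]
Since $D\geq3$, we can fix $\ell$ so that $C\ell^{2-D}\leq1/2$. Iterating with the
parameters $s,s/2,s/4,\ldots$ and noting that $n_k\leq C$, we obtain
$\E e^{sn_0}\leq\exp[2C\ell s+Cs]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths} for polynomial growth]
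Apply Lemma~\ref{lem:net} with $R=1$ and with $k$ large enough that
$\Lambda\subseteq B(o,r_k)$. Let $\gamma$ be a simple path in $S_0$ from $o$,
stopped on leaving $\Lambda$. Then $N\leq n_0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Random weights are handled by reweighting the paths, as in the second-moment
method for percolation \cite{BPP}. We use the following observation twice. Suppose
that $\nu$ is a random finite measure on a finite set, with total mass $|\nu|$,
and that $K\geq1$ is a random kernel on that set. If $\E|\nu|=1$ and
$\E\iint K\,d\nu\,d\nu\leq Q$, then
\begin{equation}\label{eq:PZ}
\P\left(|\nu|\geq\frac12\ \text{ and }\
\frac1{|\nu|^2}\iint K\,d\nu\,d\nu\leq32Q^2\right)\geq\frac1{8Q}.
\end{equation}
Indeed, $\P(|\nu|\geq1/2)\geq1/(4Q)$ by the Paley--Zygmund inequality, while the
double integral exceeds $8Q^2$ with probability at most $1/(8Q)$. For a constant
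$w>0$, we write $\cE_w$ for $\cE_W$ with $W\equiv w$.

\begin{prop}\label{prop:random}
Let $G$ be an infinite, connected, locally finite graph with $\cE_w(o)<\infty$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item If the weights $W_e\geq0$ are independent and satisfy
$\E[W_e/(1+W_e)]\geq w/(1+w)$, then $\cE_W(o)<\infty$ with positive probability.
If the weights are almost surely positive, then this probability is one.
\item The VRJP with $W\geq w$ and the ERRW with $a\geq2w$ are transient from every
starting point.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\kappa_e=\E[W_e/(1+W_e)]$ and $g_e=W_e/(\kappa_e(1+W_e))$. Then $\E g_e=1$
and
\[
\E\left[g_e^2(1+1/W_e);\,W_e>0\right]=1/\kappa_e\leq1+1/w.
\]
Let $\mu$ attain $\cE_w(o,\Lambda)$, and set
$\nu(\gamma)=\mu(\gamma)\prod_{e\in\gamma}g_e$. This measure is supported on paths
of positive weights. It satisfies the hypotheses of \eqref{eq:PZ} with
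$K(\gamma,\gamma')=\prod_{e\in\gamma\cap\gamma'}(1+1/W_e)$ and $Q=\cE_w(o)$. Thus
$\cE_W(o,\Lambda)\leq32Q^2$ with probability at least $1/(8Q)$. These events
decrease in $\Lambda$, which proves the first assertion of (a). For positive
weights, the finiteness of $\cE_W(o)$ is unaffected by changing finitely many of
them. The second assertion follows from Kolmogorov's zero-one law.

For the VRJP, (b) is immediate from Corollary~\ref{cor:transient}. By
\cite[Theorem 1]{ST}, the ERRW has the law of the jump chain of the VRJP whose
weights are independent $\operatorname{Gamma}(a,1)$ variables. For these weights,
Cauchy--Schwarz gives
\[
\E\left[\frac{W_e}{1+W_e}\right]\geq\frac{(\E W_e)^2}{\E[W_e(1+W_e)]}
=\frac a{a+2}\geq\frac w{1+w}
\]
when $a\geq2w$. We conclude by (a) and Corollary~\ref{cor:transient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Stop the paths of the EIT($\theta$) measure on leaving $\Lambda$ and erase their
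loops. This shows that $\cE_w(o)<\infty$ whenever $1+1/w<1/\theta$, that is,
whenever $w>\theta/(1-\theta)$. Now apply Proposition~\ref{prop:random}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is transient, Proposition~\ref{prop:paths} gives $\cE_w(o)<\infty$ for
$w=1/s_0$. Proposition~\ref{prop:random}(b) then yields (ii) and (iii). If $G$ is
recurrent, both processes are recurrent for all constant weights by \cite{Pou}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
It suffices to find $w$ such that, with positive probability, some cluster of
$G_p$ contains a vertex $x$ for which $\cE_w(x)$, computed in that cluster, is
finite. Such a cluster is infinite, and Proposition~\ref{prop:random}(b) applies
to it. Its existence is an automorphism-invariant event, and so has probability
one by ergodicity.

\medskip\noindent
\textbf{General graphs.} Let $w_0=1/s_0$, so that $\cE_{w_0}(o)<\infty$ in $G$.
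Give weight $2w_0$ to open edges and weight $0$ to closed edges.
Proposition~\ref{prop:random}(a) applies when $p\geq(1+2w_0)/(2+2w_0)$, and gives
the claim with $w=2w_0$.

\medskip\noindent
\textbf{Polynomial growth.} Let $p>p_c$, and use the notation of
Lemma~\ref{lem:net}. Call $u\in\cN_0$ \textbf{good} if both of the following hold:
\begin{itemize}
\item an open path joins $B(u,10R)$ to the boundary of $B(u,100R)$;
\item the configuration restricted to $B(u,50R)$ has at most one cluster that
meets both $B(u,20R)$ and the boundary of $B(u,50R)$.
\end{itemize}
Contreras, Martineau, and Tassion \cite[Proposition 1.3]{CMT} proved that the
probability of being good tends to $1$ as $R\to\infty$. If $u$ is good, the
cluster in the second condition exists, and we denote it by $K_u$. If $u$ and $v$
are good and adjacent, the starting point of the open path from $B(v,10R)$ lies in
both $K_u$ and $K_v$.

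The events of being good have a dependency graph whose degrees are bounded
independently of $R$. By \cite{LSS}, we can fix $R$ and a coupling in which the
good points contain a Bernoulli site percolation $\xi$ on $\cN_0$ of density
$e^{-s_1/2}$. Define $w$ by $(1+1/w)^{\vol(50R)}=e^{s_1/2}$. When $o$ is good, pick
$x\in K_o$ by a deterministic rule.

Let $\Lambda\supseteq B(o,50R)$ be finite, choose $k$ with
$\Lambda\subseteq B(o,r_k)$, and let $\pi$ be the law of $S_0$. If
$S_0\subseteq\xi$, then $\bigcup_{u\in S_0}K_u$ is connected in $G_p$, contains
$x$, and is not contained in $\Lambda$. It therefore contains an open simple path
from $x$, stopped on leaving $\Lambda$. The paths obtained in this way from two
sets $S_0,S_0'\subseteq\xi$ share at most $\vol(50R)\,n_0$ edges. Set
\[
\nu(S_0)=\pi(S_0)\,e^{s_1|S_0|/2}\,\one(S_0\subseteq\xi)
\qquad\text{and}\qquad K(S_0,S_0')=e^{s_1n_0/2}.
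\]
Then $\E|\nu|=1$. Since $|S_0\cap S_0'|\leq n_0$, Lemma~\ref{lem:net} gives
$\E\iint K\,d\nu\,d\nu\leq Q:=e^{C_1s_1}$. By \eqref{eq:PZ}, with probability at
least $1/(8Q)$ the vertex $o$ is good and $\cE_w(x,\Lambda)\leq32Q^2$ in the
cluster of $x$. These events decrease in $\Lambda$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
The equality is \eqref{eq:symmetry}. For the inequality, let
$\gamma_1,\ldots,\gamma_q$ be independent copies of the path from
Proposition~\ref{prop:paths}, and let $N_{ij}$ count the vertices shared by
$\gamma_i$ and $\gamma_j$. Theorem~\ref{thm:polymer} and \eqref{eq:IG} give
\[
\E\,\psi_\Lambda(o)^q\leq\E\exp\Bigl[\frac1W\sum_{i<j}N_{ij}\Bigr].
\]
Partition the pairs $\{i,j\}$ into $q$ matchings. Each matching has at most $q/2$
pairs, and the variables $N_{ij}$ within it are independent. By H\"older's
inequality, the right-hand side is at most $(\E e^{qN/W})^{q/2}$. This is at most
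$e^{Cq^2/W}$ when $q\leq s_0W$.
\end{proof}

Our arguments do not reach the critical probability on every graph.

\begin{question}
Does Theorem~\ref{thm:perc} hold with $p_0=p_c$ for amenable transitive graphs of
superpolynomial growth? On graphs of bounded degree, does the existence of a
transient phase for the VRJP imply the existence of an \emph{EIT} measure?
\end{question}

For the first question it would suffice, by Theorem~\ref{thm:criterion}, to
construct EIT measures on supercritical clusters, with a parameter depending only
on $G$ and $p$. This would strengthen the transience theorem of \cite{DERST}.

\end{document}
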